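\documentclass[12pt, a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Mat}{\mathrm{M}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Coh}{\operatorname{Coh}}
\newcommand{\Eis}{\operatorname{Eis}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\oH}{\operatorname{H}}
\newcommand{\oL}{\operatorname{L}}
\newcommand{\oZ}{\operatorname{Z}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
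\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\bi}{\mathbf i}
\newcommand{\bp}{\mathbf p}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{introcor}[introtheorem]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prpl}[lem]{Proposition}
\theoremstyle{remark}
\newtheorem*{example}{Example}

\begin{document}

\title[Godement-Jacquet integrals and Deligne's conjecture]{Godement-Jacquet integrals and Deligne's conjecture over totally imaginary fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ be any regular algebraic cuspidal representation of $\GL(n)$ over a number field containing a CM field. We prove the rationality predicted by Deligne's conjecture for all critical values of the twists of $\pi$ by Hecke characters of large weight, and we interpolate these values by a bounded $p$-adic measure. No self-duality, regularity or ordinarity is imposed on $\pi$.
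\end{abstract}

\maketitle

\section{Introduction}

This paper determines the periods of the critical values of standard L-functions of $\GL(n)$ in the range of weights which is governed by a CM type. For $n=1$ this range contains all critical values over totally imaginary fields, and their theory is due to Damerell, Shimura, Katz, Blasius, Kings-Sprang and Kufner. We extend it to every $n$. Rationality is treated first, and $p$-adic interpolation in Section \ref{padic}.

Fix a totally imaginary number field $k$ of degree $2r$, with adele ring $\A$ and set of complex embeddings $\cE$. Put
\[
 G:=\GL_n,\qquad b:=\frac{n(n-1)}{2},\qquad \bi:=\sqrt{-1}.
\]
Fix a weight
\[
 \mu=(\mu^\iota)_{\iota\in\cE},\qquad \mu^\iota=(\mu_1^\iota\geq\cdots\geq\mu_n^\iota)\in\Z^n,
\]
and write $\abs{\mu^\iota}:=\sum_i\mu_i^\iota$. Let $F_\mu=\bigotimes_\iota F_{\mu^\iota}$ be the irreducible algebraic representation of $G(k\otimes\C)$ of highest weight $\mu$. Let $\Coh(\mu)$ be the set of irreducible cuspidal automorphic representations $\pi$ of $G(\A)$ such that $F_\mu^\vee\otimes\pi_\infty$ has nonzero relative Lie algebra cohomology. As $\mu$ varies, these are the regular algebraic cuspidal representations. The central character $\omega$ of $\pi\in\Coh(\mu)$ is an algebraic Hecke character, with $\omega_\infty(z)=\prod_\iota\iota(z)^{\abs{\mu^\iota}}$.

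We use the motivic normalization throughout: $\oL(s,\pi)$ denotes the finite part of the standard L-function, evaluated at $s-\frac{n-1}{2}$. For $\sigma\in\Aut(\C)$ there is a conjugate ${}^\sigma\pi\in\Coh({}^\sigma\mu)$, where $({}^\sigma\mu)^{\sigma\iota}=\mu^\iota$ \cite[Th\'eor\`eme 3.13]{Clo}.

Let $\Sigma\subset\cE$ contain exactly one embedding above each archimedean place. We say that $\mu$ \emph{has type} $\Sigma$ if
\begin{equation}\label{type}
 \mu_n^\iota\geq n\quad\textrm{for }\iota\in\Sigma,\qquad\textrm{and}\qquad
 \mu_1^\iota\leq 0\quad\textrm{for }\iota\notin\Sigma.
\end{equation}
If moreover $\pi\in\Coh(\mu)$, then $\Sigma$ is read off from $\omega_\infty$. By Weil's description of infinity types, it is therefore a \emph{CM type}, by which we mean that it is lifted from a CM type of a CM subfield of $k$. Conversely, given a CM type $\Sigma$, every regular algebraic cuspidal representation acquires type $\Sigma$ after a twist by a Hecke character of large weight. Under \eqref{type}, an integer $j$ is critical for $\oL(s,\pi)$ if and only if $\mu+j$ has type $\Sigma$. It thus suffices to study the point $s=0$.

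Both $\Sigma$ and $\sigma\Sigma$ are in bijection with the set of archimedean places. Write $\varepsilon(\sigma)=\varepsilon(\sigma,\Sigma)$ for the sign of the permutation of this set induced by $\sigma:\Sigma\to\sigma\Sigma$.

\begin{introtheorem}\label{main}
Let $n\geq 2$, let $\mu$ have type $\Sigma$, and let $\pi\in\Coh(\mu)$ have central character $\omega$. Then $\oL(0,\omega)\neq0$, and for all $\sigma\in\Aut(\C)$,
\[
 \sigma\left((2\pi\bi)^{rb}\,\frac{\oL(0,\pi)}{\oL(0,\omega)}\right)
 =\varepsilon(\sigma)^{n-1}\,(-1)^{b\,\#(\Sigma\setminus\sigma\Sigma)}\,
 (2\pi\bi)^{rb}\,\frac{\oL(0,{}^\sigma\pi)}{\oL(0,{}^\sigma\omega)}.
\]
In particular, $(2\pi\bi)^{rb}\oL(0,\pi)/\oL(0,\omega)$ is an algebraic number.
\end{introtheorem}

Central values are included. The theorem contains no automorphic period and no undetermined archimedean constant, so it can be compared with Deligne's conjecture itself \cite[Conjecture 2.8]{De}. Let $M$ be a motive over $k$ (for absolute Hodge cycles) of rank $n$, with coefficients in a number field $E\subset\C$. We say that $M$ is \emph{attached} to $\pi$ if
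\begin{itemize}
\item its L-functions at the embeddings $\sigma|_E$ are the $\oL(s,{}^\sigma\pi)$;
\item its Hodge numbers at $\iota$ are $i-1-\mu_i^\iota$ $(1\leq i\leq n)$; and
\item $(\wedge^nM)(b)$ is the CM motive of $\omega$.
\end{itemize}

\begin{introcor}\label{cordel}
Let $\pi$ be as in Theorem \ref{main}. Every motive $M$ attached to $\pi$ satisfies Deligne's conjecture at $s=0$, that is,
\[
 \oL(0,M)\in E\cdot c^+(\mathrm{Res}_{k/\Q}M)\subset E\otimes\C.
\]
\end{introcor}

Potential automorphy then gives a statement with no automorphic hypothesis.

\begin{introcor}\label{corell}
Let $C$ be an elliptic curve without complex multiplication over a CM field $k$, and let $n\geq2$. Let $\chi$ be an algebraic Hecke character with $\chi_\infty(z)=\prod_\iota\iota(z)^{a_\iota}$, where $a_\iota\geq n$ for $\iota$ in a CM type $\Sigma$ and $a_\iota\leq0$ for $\iota\notin\Sigma$. Assume that $a_\iota+a_{\bar\iota}\geq n+2$, so that the Euler product of
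\[
 M=\Sym^{n-1}\oH^1(C)\otimes M(\chi)
\]
converges absolutely at $s=0$. Then $M$ satisfies Deligne's conjecture at $s=0$.
\end{introcor}

The convergence assumption is not needed when the symmetric power is automorphic over $k$, by Corollary \ref{cordel}. Our second main result, Theorem \ref{main2} of Section \ref{padic}, extends the $p$-adic L-function of Katz to $\GL(n)$. It requires the CM type to be ordinary at $p$, but it allows the components of $\pi$ above $p$ to be arbitrary.

\begin{example}
Let $k\subset\C$ be imaginary quadratic, and let $C/k$ be a modular elliptic curve without complex multiplication. (Modularity is announced for all such curves in \cite{OAI}.) Let $\chi_\infty(z)=z^a\bar z^{-c}$ with $a\geq2$ and $c\geq0$. Theorem \ref{main} says that
\[
 2\pi\bi\cdot\frac{\oL(0,\oH^1(C)\otimes\chi)}{\oL(0,\chi^2)}\in\overline\Q.
\]
By Damerell's theorem, the numerator is then an algebraic multiple of $\Omega^{2a+2c}(2\pi\bi)^{-2c-1}$, where $\Omega$ is a period of an elliptic curve over $\overline\Q$ with complex multiplication by $k$. When $C$ descends to $\Q$ this is a classical result of Shimura (\emph{cf.} \cite{BDP}). The general curve has no known relation to a Shimura variety. Up to complex conjugation, this covers all critical values of all Hecke twists of $C$, except the values at $s=1$ of the twists of finite order.
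\end{example}

The exception in the example reflects the scope of the paper. When the Hodge numbers at some embedding lie on both sides of the critical point, the expected period is no longer that of a Hecke character, and we prove nothing.

For $n=1$, Deligne's conjecture was proved by Blasius \cite{Bl} over CM fields and by Kufner \cite{Ku} in general; see also Jin-Liu-Sun \cite{JLS}. The $p$-adic L-function is due to Katz \cite{Ka} and Kings-Sprang \cite{KS}. For $n\geq2$ and conjugate self-dual $\pi$ over a CM field, there are results on twists of $\pi$ which are obtained from unitary groups; see Harris \cite{Ha}, Guerberoff \cite{Gu} and Eischen-Harris-Li-Skinner \cite{EHLS}. Without self-duality, the modular symbols whose nonvanishing was proved by Sun \cite{Sun} lead to rationality results for Rankin-Selberg convolutions with interlacing weights, in terms of Whittaker periods \cite{LLS, JLLS}. Eisenstein cohomology gives the ratios of successive critical values (Raghuram \cite{Ra}) and, over $\Q$ and under regularity conditions, cross ratios of L-values (Chen \cite{Ch}). These results do not identify the period of a general $\pi$ with a motivic one. To our knowledge, Theorems \ref{main} and \ref{main2} are new already for Bianchi modular forms.

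The proof runs as follows. The locally symmetric space $Y$ of $G$ has dimension $d-1$, where $d=rn^2$. With the complex structure given by $\Sigma$, the quotient of $\Mat_n(k\otimes\R)$ by a lattice is a CM abelian variety of dimension $d$. Arithmetic subgroups of $G\times G$ act on it by left and right multiplication. Its Eisenstein-Kronecker class has degree $d-1$ on $Y\times Y$, and is thus an operator of degree zero on the cohomology of $Y$. We show that on cuspidal cohomology this operator is the Godement-Jacquet zeta integral. Its archimedean factor plays the role of the modular symbol of \cite{Sun}. Here it is the integral of a closed form over a fibre transverse to the diagonal, and it turns out to be Siegel's gamma integral. Finally, the algebraic origin of the class shows that $\sigma$ multiplies it by a scalar which depends only on the central character. The same scalar appears for $n=1$, and it cancels in the quotient.

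The Eisenstein-Kronecker classes are those of Kings-Sprang \cite{KS}, in a dual formulation. The Gaussian forms representing them are, over imaginary quadratic fields, those of Bergeron-Charollois-Garc\'ia \cite{BCG}. Both papers obtain Hecke L-values by restricting to tori, and comparison with a central character in that setting was proposed by Harder-Schappacher \cite{HS}. What is new here is the restriction to $G\times G$, its evaluation, and the resulting theorems.

Section \ref{ek} constructs the classes in the generality that we need. In Section \ref{eis} they are specialized to $G\times G$, and in Section \ref{gj} they are paired with cusp forms. Theorem \ref{main} and its corollaries are proved in Section \ref{pmain}. Section \ref{padic} contains the $p$-adic theory.

\section{Eisenstein-Kronecker classes}\label{ek}

\subsection{The universal vector extension}\label{uve}

Let $A=V/\Lambda$ be a complex abelian variety of dimension $d$, on which a group $\Delta$ acts by group automorphisms. Write $\Lambda\otimes\C=V\oplus\overline V$ for the Hodge decomposition, and $(\xi,\bar\xi)$ for the components of $\xi\in\Lambda\otimes\R$. The universal vector extension of $A$ is
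\[
 A^\natural=(V\oplus\overline V)/\Lambda.
\]
Every torsion point $\zeta$ of $A$ has a unique torsion lift $\zeta^\natural=(\zeta,\bar\zeta)$.

Let $\cO^\natural$ be the direct image on $A$ of the structure sheaf of $A^\natural$. Its holomorphic sections are $\Lambda$-invariant functions of $(z,u)$ which are polynomial in $u\in\overline V$. It is the union of the vector bundles obtained by bounding the degree in $u$. In the analytic category, all complexes below are direct limits over this degree.

The substitution $u=\bar z+u'$ trivializes these bundles smoothly and $\Delta$-equivariantly. Thus the Dolbeault complex $\cA(U)$ of $\cO^\natural$ on an open set $U\subset A$ consists of the $(0,*)$-forms on $U$ with values in polynomials in $u'$. Its differential is $\bar\partial-\sum_jd\bar z_j\,\partial/\partial u'_j$. Let $\cK\subset\cA(A)$ be the subcomplex of translation invariant forms.

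\begin{lem}\label{acyc}
The inclusions $\C\subset\cK\subset\cA(A)$ are quasi-isomorphisms. Consequently, $\RG(A,\cO^\natural)=\C$.
\end{lem}
\begin{proof}
Up to sign, $\cK$ is the polynomial de Rham complex of $\overline V$. The forms of mean zero are a complement of $\cK$. When they are filtered by the degree in $u'$, the graded pieces are sums of copies of the mean zero part of the usual Dolbeault complex, which is acyclic. The last assertion follows by GAGA.
\end{proof}

\subsection{The algebraic class}\label{alg}

Put
\[
 \cP:=\Sym V\otimes\Sym\overline V^*\otimes\wedge^dV.
\]
We write its elements as $P=P(w,u)\,dw$, where $P(w,u)$ is a polynomial on $V^*\times\overline V$ and $dw$ is a constant form of top degree on $V^*$.

Let $D\subset A$ be a finite $\Delta$-stable set of torsion points. The local cohomology of $\cO^\natural$ along $D$ is concentrated in degree $d$, and we identify it with
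\[
 \cP_D:=\bigoplus_{\zeta\in D}\cP.
\]
Namely, we translate by $\zeta^\natural$, use the formal exponential of $A^\natural$, and let $P(w,u)\,dw_1\wedge\cdots\wedge dw_d$ correspond to the class
\[
 P(-\partial_z,u)\left[\frac{1}{z_1\cdots z_d}\right].
\]
This identification is $\Delta$-equivariant. It is purely algebraic once the splitting $\Lie A^\natural=V\oplus\overline V$ is given.

Put $\cC:=\RG(A\setminus D,\cO^\natural)$, computed in the Zariski topology. By Lemma \ref{acyc} there is a distinguished triangle
\begin{equation}\label{tri}
 \C\longrightarrow\cC\longrightarrow\cP_D[1-d]
\end{equation}
in the derived category of $\Delta$-modules. Passing to hyperhomology gives an exact sequence
\begin{equation}\label{hyper}
 \C\longrightarrow\HH_0(\Delta,\cC)\longrightarrow\oH_{d-1}(\Delta,\cP_D)\longrightarrow0.
\end{equation}

Let $f$ be a finitely supported $\Delta$-invariant function on the torsion points of $A\setminus D$, with $\sum_\tau f(\tau)=0$. The evaluation map
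\[
 \ev_f:\cC\to\C,\qquad F\mapsto\sum_\tau f(\tau)F(\tau^\natural)
\]
kills the constants. By \eqref{hyper} it induces a linear functional
\[
 e_f:\oH_{d-1}(\Delta,\cP_D)\to\C.
\]
Equivalently, $e_f$ is an element of $\oH^{d-1}(\Delta,\cP_D^*)$.

\subsection{An explicit representative}\label{expl}

Assume that $\Delta$ acts freely and properly on a contractible manifold $B$. Let $\tilde B\to B$ be an equivariant principal $\R_+$-bundle. Assume that we are given an equivariant family of Hermitian metrics on $V$, parametrized by $\tilde B$, such that $t\in\R_+$ multiplies the metric by $t$.

Define $w:\tilde B\times V\to V^*$ by letting $w$ be the inner product with $z\in V$. It is conjugate linear in $z$, and $\la w,z\ra=\abs{z}^2$. For $P\in\cP$, pulling back by $w$ defines a $d$-form
\[
 \varphi_P(z,u):=e^{-\la w,z\ra}P(w,u)\,dw
\]
on $\tilde B\times V$, of type $(0,*)$ along $V$. It has top degree in $w$ and is holomorphic in $(w,z,u)$. Hence it is killed by $d_{\tilde B}+\bar\partial_z$. For $\xi\in V$, let $\varphi_P(\xi)$ be the restriction of $\varphi_P(z,\bar\xi)$ to $\tilde B\times\{\xi\}$. For $(\zeta,P)\in\cP_D$ put
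\[
 \Theta_f(\zeta,P):=\int_{\R_+}\ \sum_\tau f(\tau)\sum_{\xi\in\tau-\zeta+\Lambda}\varphi_P(\xi),
\]
where the integral is taken along the fibres of $\tilde B\to B$.

\begin{prpl}\label{rep}
The integral converges. It defines a closed $\Delta$-equivariant $\cP_D^*$-valued $(d-1)$-form on $B$. Its class is $\pm e_f$, with a sign depending only on $d$.
\end{prpl}
\begin{proof}
Let $\cA_B(U)$ and $\cK_B$ be the analogs of $\cA(U)$ and $\cK$ on $B\times U$, with $d_B$ added to the differential. By the Poincar\'e lemma, they are quasi-isomorphic to $\cA(U)$ and $\cK$. By Lemma \ref{acyc}, the complex
\[
 \mathcal Q:=\cA_B(A\setminus D)/\cK_B
\]
is quasi-isomorphic to $\cA_B(A\setminus D)/\cA_B(A)$. So its cohomology is concentrated in degree $d-1$, where it is the analytic local cohomology along $D$.

Consider the closed form
\[
 \theta:=\sum_{\lambda\in\Lambda}\varphi_P(z-\zeta+\lambda,\,u-\bar\zeta+\bar\lambda)
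\]
on $\tilde B\times A$, and let $\theta^0$ be its mean over $A$. Off $D$, the form $\theta$ decays exponentially as $t\to\infty$. By Poisson summation, $\theta-\theta^0$ decays exponentially in $1/t$ as $t\to0$. Both estimates are locally uniform and hold for all derivatives. Trivialize $\tilde B\to B$ and put
\[
 \eta(\zeta,P):=\int_1^\infty\theta+\int_0^1(\theta-\theta^0).
\]
Modulo $\cK_B$, this form is closed and independent of the trivialization. Thus $\eta:\cP_D[1-d]\to\mathcal Q$ is a map of complexes of $\Delta$-modules.

Restrict to a point of $B$, choose orthonormal coordinates on $V$, and translate $\zeta^\natural$ to $0$. The terms with $\lambda\neq0$ are smooth near $0$. Since $w$ is antiholomorphic in $z$, the form $\eta(\zeta,P)$ agrees, up to a form which is smooth at $0$, with $P(-\partial_z,u)$ applied to
\[
 \int_0^\infty e^{-t\abs z^2}\,d(t\bar z_1)\wedge\cdots\wedge d(t\bar z_d)
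 =\frac{(d-1)!}{\abs z^{2d}}\sum_{j}(-1)^{j-1}\bar z_j\bigwedge_{i\neq j}d\bar z_i.
\]
This is the Bochner-Martinelli form. Up to sign, it represents the \v{C}ech class $[1/z_1\cdots z_d]$ \cite[Chapter 5, \S1]{GH}. Hence, up to sign, $\eta$ induces on cohomology the natural map from algebraic to analytic local cohomology.

The comparison map $\cC\to\cA_B(A\setminus D)$ and the triangle \eqref{tri} give a second morphism $\cP_D[1-d]\to\mathcal Q$, which also induces the natural map. Both complexes have cohomology in a single degree, so the two morphisms agree up to sign in the derived category.

Finally, $\ev_f$ sets $u'=0$ and sums against $f$, so it kills $\cK_B$. It therefore maps $\mathcal Q$ to the de Rham complex of $B$, which resolves $\C$. Its compositions with the two morphisms are $\Theta_f$ and $e_f$.
\end{proof}

\section{Eisenstein classes for $\GL(n)\times\GL(n)$}\label{eis}

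In this section and the next, $n\geq1$, and $\mu$ has type $\Sigma$ for a CM type $\Sigma$. Put $d:=rn^2$. Fix an ordering of the archimedean places; it orders every CM type.

\subsection{Cuspidal cohomology}\label{cusp}

Let $X$ be the space of positive definite Hermitian elements of $\Mat_n(k\otimes\R)$, with the action $g.x=gxg^*$. It has dimension $d$, and we fix an orientation of it. For neat open compact subgroups $K\subset G(\A_f)$, put
\[
 Y_K:=G(k)\backslash\big(X/\R_+\times G(\A_f)/K\big).
\]
We write $Y$ for this tower of oriented manifolds of dimension $d-1$. Fix a Haar measure on $G(\A_f)$ for which open compact subgroups have rational volume, and put $\int_Y:=\mathrm{vol}(K)\int_{Y_K}$.

For $\pi\in\Coh(\mu)$, let
\[
 \oH(\pi)\subset\oH^*_c(Y,F_\mu^\vee)\qquad\textrm{and}\qquad\oH(\pi^\vee)\subset\oH_c^*(Y,F_\mu)
\]
be the isotypic subspaces of $\pi_f$ and $\pi_f^\vee$. We use the following standard facts (see \cite{Bo}, \cite[\S3.5]{Clo}, \cite{Fr} and \cite{JS}).
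\begin{itemize}
\item Rapidly decreasing forms compute $\oH^*_c$. Their integrals against closed forms of moderate growth compute the cup product pairing.
\item The spaces $\oH(\pi)$ and $\oH(\pi^\vee)$ are represented by closed cusp forms belonging to $\pi$ and $\pi^\vee$. They are dual to each other.
\item The $\sigma$-linear isomorphism $F_\mu\to F_{{}^\sigma\mu}$ and its dual carry these spaces to the corresponding ones for ${}^\sigma\pi$.
\end{itemize}
For $\beta\in\oH(\pi)$ and $\alpha\in\oH(\pi^\vee)$, homogeneous of complementary degrees, put
\[
 m_{\beta,\alpha}(g):=\int_Yg\beta\wedge\alpha\qquad(g\in G(\A_f)).
\]
This is a finite sum of matrix coefficients of $\pi_f$. Every matrix coefficient arises in this way, and the degree of $\alpha$ may be fixed in advance. Moreover $\sigma\circ m_{\beta,\alpha}=m_{\sigma\beta,\sigma\alpha}$.

\subsection{The theta form}

Let $(g,h)\in G\times G$ act on $\Mat_n$ by $\xi\mapsto g\xi h^{-1}$. Decompose
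\[
 \Mat_n(k)\otimes\C=V\oplus\overline V,\qquad V=\bigoplus_{\iota\in\Sigma}\Mat_n(\C),\qquad\overline V=\bigoplus_{\iota\notin\Sigma}\Mat_n(\C).
\]
Identify $V$ with $\Mat_n(k\otimes\R)$, and $V^*$ with $V$ by the trace form. Take
\[
 \tilde B:=(X\times X)/\R_+,\qquad B:=X/\R_+\times X/\R_+,
\]
where $t\in\R_+$ acts on $\tilde B$ by $(x,y)\mapsto(x,ty)$. The metric at $(x,y)$ is defined by
\[
 w=yz^*x^{-1}.
\]
Under $(g,h)$, the matrix $w$ goes to $hwg^{-1}$.

Put $dw:=\bigwedge_{\iota\in\Sigma}dw_\iota$, where $dw_\iota$ is the exterior product of the differentials of the entries of $w_\iota$ in a fixed order. Define
\begin{equation}\label{pmu}
 \bp_\mu:=\Big(\bigotimes_{\iota\in\Sigma}F_{\mu^\iota}(w_\iota)\det(w_\iota)^{-n}\otimes\bigotimes_{\iota\notin\Sigma}F_{\mu^\iota}(u_\iota^{-1})\Big)\,dw.
\end{equation}
Condition \eqref{type} says exactly that this is polynomial in $(w,u)$. Thus $\bp_\mu\in\cP\otimes\End(F_\mu)$. It is invariant under $G\times G$, which acts on $\End(F_\mu)$ by $S\mapsto F_\mu(h)SF_\mu(g)^{-1}$.

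Call a Schwartz function $\Phi$ on $\Mat_n(\A_f)$ \emph{admissible} if $\Phi(0)=0$ and $\int\Phi=0$. For such $\Phi$ and $g,h\in G(\A_f)$, put
\[
 \theta_\Phi:=\sum_{\xi\in\Mat_n(k)}\Phi(g^{-1}\xi h)\,\varphi_{\bp_\mu}(\xi),
 \qquad \Eis_\mu(\Phi):=\int_{\R_+}\theta_\Phi.
\]

Let $K$ be so small that $\Phi$ is bi-$K$-invariant. The component of $Y_K\times Y_K$ through $(g,h)$ is $\Delta\backslash B$, for an arithmetic subgroup $\Delta\subset G(k)\times G(k)$. Choose a $\Delta$-stable $\cO_k$-lattice $\Lambda\subset\Mat_n(k)$ under which $\xi\mapsto\Phi(g^{-1}\xi h)$ is invariant, and let $f$ be the induced function on $\Mat_n(k)/\Lambda$. Let $A_0$ be the torus $(k\otimes\R)/\cO_k$ with the complex structure $\Sigma$. It is an abelian variety because $\Sigma$ is a CM type. Hence so is
\[
 A:=V/\Lambda=\Lambda\otimes_{\cO_k}A_0.
\]
Proposition \ref{rep}, with $D=\{0\}$, now shows that $\Eis_\mu(\Phi)$ is a closed $\End(F_\mu)$-valued $(d-1)$-form on $Y\times Y$. On our component, its class is $\pm e_f(\bp_\mu)$.

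\subsection{Conjugation}

\begin{lem}\label{conj}
Let $\sigma\in\Aut(\C)$. There are $c=(c_\iota)\in(k\otimes\C)^\times$ and $c_f\in\A_f^\times$, depending only on $\sigma$ and $\Sigma$, such that
\[
 \sigma[\Eis_\mu(\Phi)]=\varepsilon(\sigma)^n\prod_{\iota\in\cE}c_\iota^{\abs{({}^\sigma\mu)^\iota}}\cdot[\Eis_{{}^\sigma\mu}(\Phi')],
 \qquad\Phi'(\xi):=\sigma\big(\Phi(c_f^{-1}\xi)\big),
\]
for all $n\geq1$, all $\mu$ of type $\Sigma$, and all admissible $\Phi$.
\end{lem}
\begin{proof}
The conjugate $A_0^\sigma$ has an action of $\cO_k$ of type $\sigma\Sigma$. Choose a uniformization $A_0^\sigma=(k\otimes\R)/\mathfrak a$, where $\mathfrak a$ is a fractional ideal. The Lie algebras of the universal vector extensions of $A_0$ and $A_0^\sigma$ are then both $k\otimes\C$. The bijection between them induced by $\sigma$ is $k$-linear and $\sigma$-linear, so it equals $c\cdot(1\otimes\sigma)$ for some $c\in(k\otimes\C)^\times$. On torsion points, $\sigma$ is an $\cO_k$-linear isomorphism $k/\cO_k\to k/\mathfrak a$. So it is multiplication by a finite idele $c_f$.

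Now $A^\sigma=\Lambda\otimes_{\cO_k}A_0^\sigma=\Mat_n(k\otimes\R)/\mathfrak a\Lambda$, compatibly with $\Delta$. By functoriality, $\sigma$ acts by $c\cdot(1\otimes\sigma)$ on $\Lie A^\natural$ and by $c_f$ on torsion points. The splitting $V\oplus\overline V$ is a splitting into sums of $k$-eigenspaces, so $\sigma$ respects it. The construction of Section \ref{alg} therefore commutes with $\sigma$:
\[
 \sigma\big(e_f(\bp_\mu)\big)=e_{f'}(\sigma\bp_\mu),
\]
where $f'$ is the function induced by $\Phi'(g^{-1}\xi h)$.

The map $1\otimes\sigma$ permutes the forms $dw_\iota$, which have degree $n^2$. Hence it sends $\bp_\mu$ to $\varepsilon(\sigma)^{n}\bp_{{}^\sigma\mu}$. Counting $dw$, the element $\bp_\mu$ has degree $\abs{\mu^\iota}$ in $w_\iota$ for $\iota\in\Sigma$, and degree $-\abs{\mu^\iota}$ in $u_\iota$ for $\iota\notin\Sigma$. The same holds for ${}^\sigma\mu$. Since $c$ acts on $V$ directly and on $\overline V^*$ by its inverse, it multiplies $\bp_{{}^\sigma\mu}$ by the stated product.
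\end{proof}

\section{The Godement-Jacquet pairing}\label{gj}

\subsection{The result}

Let $\pi\in\Coh(\mu)$. For a Schwartz function $\Phi$ on $\Mat_n(\A_f)$ and a finite sum $m$ of matrix coefficients of $\pi_f$, put
\[
 \oZ(s,\Phi,m):=\int_{G(\A_f)}\Phi(g)\,m(g)\,\abs{\det g}^s\,dg.
\]
It converges for $\mathrm{Re}\,s\gg0$. By \cite[Theorem 3.3]{GJ}, the local zeta integrals at a place $v$ are rational functions of $q_v^{-s}$, and they span the fractional ideal of $\C[q_v^{\pm s}]$ generated by $\oL(s,\pi_v)$. Their Laurent coefficients are finite sums of values of $\Phi\cdot m$ with rational weights. Consequently
\[
 \oZ^\natural(\Phi,m):=\frac{\oZ(s,\Phi,m)}{\oL(s,\pi)}\bigg|_{s=0}
\]
is well defined and is not identically zero, and
\begin{equation}\label{zsigma}
 \sigma\big(\oZ^\natural(\Phi,m)\big)=\oZ^\natural(\sigma\circ\Phi,\sigma\circ m).
\end{equation}

Put
\[
 \Gamma_\mu(s):=\prod_{\iota\in\Sigma}\prod_{i=1}^n\Gamma(s+\mu_i^\iota+1-i).
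\]
By \eqref{type}, $\Gamma_\mu(0)$ is a positive integer. Let $o(\Sigma)=\pm1$ be the sign such that the pull-back of $dw$ to $X$ under $x\mapsto(x_\iota^{-1})_{\iota\in\Sigma}$ is $o(\Sigma)\,\bi^{rb}$ times a positive form. It exists because each of the $rb$ pairs of off-diagonal entries contributes a purely imaginary factor. Replacing $\iota$ by $\bar\iota$ transposes $x_\iota$, which multiplies $dw_\iota$ by $(-1)^b$. Hence
\begin{equation}\label{orient}
 o(\sigma\Sigma)=(-1)^{b\,\#(\Sigma\setminus\sigma\Sigma)}\,o(\Sigma).
\end{equation}

\begin{prpl}\label{pair}
For all admissible $\Phi$, and all $\alpha,\beta$ as in Section \ref{cusp},
\[
 \int_{Y\times Y}\beta(y)\wedge\Eis_\mu(\Phi)\wedge\alpha(x)
 =\pm\,o(\Sigma)\,(2\pi\bi)^{rb}\,\Gamma_\mu(0)\,\oZ(0,\Phi,m_{\beta,\alpha}).
\]
The sign depends only on $n$, $r$, the degree of $\alpha$ and the fixed orientation. The left hand side is the cup product pairing of $[\Eis_\mu(\Phi)]$ with $\alpha\times\beta$.
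\end{prpl}

\subsection{The archimedean integral}

At $\xi=1$ we have $w=yx^{-1}$, and $\det w:=\prod_{\iota\in\Sigma}\det w_\iota$ is positive. Put
\[
 \varphi_s:=(\det w)^s\,\varphi_{\bp_\mu}(1)\qquad(s\in\C).
\]
This $\End(F_\mu)$-valued $d$-form on $X\times X$ is invariant under the diagonal action of $G(k\otimes\R)$. It is closed for \emph{every} $s$, since it is still the pull-back of a holomorphic form of top degree in $w$.

\begin{lem}\label{siegel}
For $\mathrm{Re}\,s\gg0$ and every $y\in X$,
\[
 \int_{x\in X}\varphi_s=o(\Sigma)\,(2\pi\bi)^{rb}\,\Gamma_\mu(s)\cdot\mathrm{id}_{F_\mu}.
\]
Moreover, for each $N$ we have $\abs{\varphi_s}\ll e^{-N\operatorname{dist}(x,y)}$ once $\mathrm{Re}\,s$ is large enough.
\end{lem}
\begin{proof}
By invariance we may take $y=1$. If $t_j$ are the eigenvalues of the matrices $w_\iota$, then
\[
 \abs{\varphi_s}\ll\prod_je^{-t_j}\,t_j^{\mathrm{Re}\,s}\max(t_j,t_j^{-1})^{N_0}
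\]
with $N_0$ independent of $s$. This gives the estimate.

Since $u=1$, the integral is $o(\Sigma)\,\bi^{rb}$ times the tensor product over $\iota\in\Sigma$ of the operators
\[
 \int_{w>0}e^{-\tr w}(\det w)^{s-n}F_{\mu^\iota}(w)\,d^+w,
\]
and of the identity on the remaining factors of $F_\mu$. Here $d^+w$ is the Euclidean measure of the trace form on Hermitian matrices. Each of these operators commutes with $\mathrm U(n)$, so it is a scalar. The highest weight matrix coefficient of $F_{\mu^\iota}(w)$ is the product of powers of principal minors attached to $\mu^\iota$. The Siegel-Gindikin formula \cite[Theorem VII.1.1]{FK} thus gives the scalar $(2\pi)^b\prod_i\Gamma(s+\mu_i^\iota+1-i)$.
\end{proof}

\subsection{Proof of Proposition \ref{pair}}

Put
\[
 \tilde Y:=(G(k)\times G(k))\backslash\big(\tilde B\times G(\A_f)\times G(\A_f)\big).
\]
By the product formula,
\[
 \nu:=\abs{\det(g^{-1}h)}\prod_{\iota\in\Sigma}\det(y_\iota x_\iota^{-1})
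\]
is a function on $\tilde Y$. It identifies $\tilde Y$ with $Y\times Y\times\R_+$. The coefficients of $\theta_\Phi$ are theta series of Schwartz functions on $\Mat_n(\A)$. Since $\Phi$ is admissible, Poisson summation shows that they are $O(\min(\nu,\nu^{-1})^N)$ for every $N$, with bounds of moderate growth on $Y\times Y$. So $\Eis_\mu(\Phi)$ has moderate growth, which gives the last assertion. Moreover,
\[
 I(s):=\int_{\tilde Y}\nu^s\,\beta\wedge\theta_\Phi\wedge\alpha
\]
is entire, and $I(0)$ is, up to sign, the integral to be computed.

Let $\mathrm{Re}\,s\gg0$. Then the sum over $\xi$ may be split according to the rank. The term $\xi=0$ vanishes. The terms of rank strictly between $0$ and $n$ contribute zero, as in \cite[\S12]{GJ}: their stabilizers contain unipotent radicals, and $\alpha,\beta$ are cuspidal. The invertible matrices form one orbit of $G(k)\times G(k)$, whose stabilizer is the diagonal. Unfolding, and replacing $g$ by $hg^{-1}$, we get
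\begin{equation}\label{unfold}
 I(s)=\int_{G(\A_f)}\Phi(g)\abs{\det g}^s\left(\int_Wp_2^*\beta\wedge\varphi_s\wedge p_1^*(g^{-1}\alpha)\right)dg.
\end{equation}
Here $W:=G(k)\backslash(\tilde B\times G(\A_f))$, and $p_1,p_2:W\to Y$ are given by $x$ and $y$.

Put $\alpha':=g^{-1}\alpha$. The geodesic from $y$ to $x$ gives an equivariant homotopy between the two projections $X\times X\to X$. Since $\alpha'$ is closed, we obtain a form $\kappa$ on $W$ with
\[
 p_1^*\alpha'-p_2^*\alpha'=d\kappa.
\]
Measure forms by the metrics at $y$. Then $\kappa$ and $d\kappa$ are bounded by $e^{N\operatorname{dist}(x,y)}$ times a function of moderate growth on $Y$, with $N$ independent of $g$. The form $\beta$ is rapidly decreasing, and the volume growth of $X$ is exponential. By Lemma \ref{siegel}, the form $p_2^*\beta\wedge\varphi_s\wedge\kappa$ and its differential are therefore integrable when $\mathrm{Re}\,s\gg0$. As $\beta$ and $\varphi_s$ are closed, Stokes' theorem on the complete manifold $W$ allows us to replace $p_1^*\alpha'$ by $p_2^*\alpha'$ in \eqref{unfold}.

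The fibres of $p_2$ are copies of $X$. By Lemma \ref{siegel}, the inner integral in \eqref{unfold} is now
\[
 \pm\,o(\Sigma)\,(2\pi\bi)^{rb}\,\Gamma_\mu(s)\int_Y\beta\wedge g^{-1}\alpha.
\]
The last integral is $m_{\beta,\alpha}(g)$. Hence
\[
 I(s)=\pm\,o(\Sigma)\,(2\pi\bi)^{rb}\,\Gamma_\mu(s)\,\oZ(s,\Phi,m_{\beta,\alpha})
\]
for $\mathrm{Re}\,s\gg0$. The proposition follows by analytic continuation to $s=0$. \qed

\section{Proof of Theorem \ref{main}}\label{pmain}

\subsection{The theorem}

By the purity lemma \cite[Lemme 4.9]{Clo}, $\mu_i^\iota+\mu_{n+1-i}^{\bar\iota}$ is an integer $\mathsf w$ independent of $i$ and $\iota$. Thus $\oL(0,\omega)$ is the value at $n\mathsf w/2$ of the L-function of a unitary character. For $n\geq2$ this point is outside the open critical strip. By \eqref{type}, the gamma factors on both sides of the functional equation are finite there. Hence $\oL(0,\omega)\neq0$.

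Now let $n\geq1$. Choose $\Phi$ and $m=m_{\beta,\alpha}$ with $\oZ^\natural(\Phi,m)\neq0$. For $z\in\A_f^\times$ put $\Phi_z(\xi):=\Phi(z^{-1}\xi)$. Then
\begin{equation}\label{central}
 \Phi_z(0)=\Phi(0),\qquad\int\Phi_z=\abs z^{n^2}\int\Phi,\qquad\oZ^\natural(\Phi_z,m)=\omega(z)\oZ^\natural(\Phi,m).
\end{equation}
The infinity type of $\omega$ is not parallel, so $\omega$ differs from $1$ and from $\abs{\,\cdot\,}^{n^2}$ on $\A_f^\times$. Replace $\Phi$ by $\Phi-\Phi_z$, and then by $\Phi-\abs{z'}^{-n^2}\Phi_{z'}$, for suitable $z,z'$. We may thus assume that $\Phi$ is admissible, and still $\oZ^\natural(\Phi,m)\neq0$.

The cup product pairing commutes with $\sigma$. Apply $\sigma$ to the identity of Proposition \ref{pair}, use Lemma \ref{conj}, and then use Proposition \ref{pair} for ${}^\sigma\pi$. By \eqref{zsigma} and \eqref{central},
\[
 \oZ^\natural(\Phi',\sigma\circ m)={}^\sigma\omega(c_f)\,\sigma\big(\oZ^\natural(\Phi,m)\big).
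\]
Also $\Gamma_\mu(0)=\Gamma_{{}^\sigma\mu}(0)$. Cancelling these nonzero factors and using \eqref{orient}, we get
\begin{equation}\label{key}
 \sigma\big((2\pi\bi)^{rb}\oL(0,\pi)\big)
 =\varepsilon(\sigma)^n(-1)^{b\,\#(\Sigma\setminus\sigma\Sigma)}\,c(\sigma,\omega)\,(2\pi\bi)^{rb}\oL(0,{}^\sigma\pi),
\end{equation}
where
\[
 c(\sigma,\omega):={}^\sigma\omega(c_f)\prod_\iota c_\iota^{\abs{({}^\sigma\mu)^\iota}}.
\]
This number depends on $n$ and $\pi$ only through $\omega$. The character $\omega$ is itself a representation of $\GL_1(\A)$ whose weight $(\abs{\mu^\iota})_\iota$ has type $\Sigma$. So \eqref{key} for $n=1$ reads
\[
 \sigma\big(\oL(0,\omega)\big)=\varepsilon(\sigma)\,c(\sigma,\omega)\oL(0,{}^\sigma\omega).
\]
Dividing gives the formula of Theorem \ref{main}. Since $\pi$ and $\Sigma$ have finitely many conjugates, so does the quotient, and it is therefore algebraic. \qed

\subsection{Proof of Corollary \ref{cordel}}

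Put $N:=(\wedge^nM)(b)$, and write $c^+$ for the period of the restriction of scalars to $\Q$. Kufner's theorem \cite{Ku} states that $\oL(0,N)\in E\cdot c^+(N)$. It remains to compare the two periods.

For an embedding $e:E\to\C$, let $\Sigma_e$ be the set of $\iota$ at which the Hodge numbers of $M\otimes_{E,e}\C$ are negative. At all other $\iota$ they are nonnegative, by \eqref{type}. We have $\Sigma_{\sigma e}=\sigma\Sigma_e$. Let $J$ be the direct factor of $k\otimes E$ with $J\otimes_{E,e}\C=\C^{\Sigma_e}$. A basis of $M_{\mathrm{dR}}$ over $k\otimes E$ gives identifications
\[
 M_{\mathrm{dR}}/F^0=J^n,\qquad N_{\mathrm{dR}}/F^0=J.
\]
Fix an $E$-basis of $J$, and let $\nabla_e$ be its determinant in the ordered standard basis of $\C^{\Sigma_e}$. Then
\[
 \sigma(\nabla_e)=\varepsilon(\sigma,\Sigma_e)\nabla_{\sigma e}.
\]

Choose an $E$-basis of the Betti realization of $M$ at each $\iota\in\Sigma$, and transport it to $\bar\iota$ by complex conjugation. Let $\delta_{\iota,e}$ be the determinant of the comparison isomorphism at $(\iota,e)$. The sums of conjugate basis vectors form a basis of the invariant part of the Betti realization. Since complex conjugation acts on $\Q(b)$ by $(-1)^b$, we find
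\[
 c^+(M)_e=\pm\nabla_e^{-n}\prod_{\iota\in\Sigma_e}\delta_{\iota,e},\qquad
 c^+(N)_e=(-1)^{b\,\#(\Sigma_e\setminus\Sigma)}(2\pi\bi)^{rb}\,\nabla_e^{-1}\prod_{\iota\in\Sigma_e}\delta_{\iota,e},
\]
where the first sign is independent of $e$. Therefore
\[
 Q_e:=\frac{\oL(0,M)_e/c^+(M)_e}{\oL(0,N)_e/c^+(N)_e}
 =\pm(-1)^{b\,\#(\Sigma_e\setminus\Sigma)}\,\nabla_e^{n-1}\,(2\pi\bi)^{rb}\,\frac{\oL(0,M)_e}{\oL(0,N)_e}.
\]
Note that
\[
 \#(\Sigma_e\setminus\Sigma)+\#(\Sigma_e\setminus\sigma\Sigma_e)\equiv\#(\sigma\Sigma_e\setminus\Sigma)\pmod2.
\]
So Theorem \ref{main} gives $\sigma(Q_e)=Q_{\sigma e}$ for all $\sigma$ and $e$. This means that $(Q_e)_e\in E$. \qed

\subsection{Proof of Corollary \ref{corell}}

By \cite[\S7.1]{ACC}, there is a finite Galois CM extension $k'/k$ over which $\Sym^{n-1}\oH^1(C)$ corresponds to a cuspidal representation of weight $0$. By solvable descent \cite[Proposition 6.5.13]{ACC}, the same holds over every intermediate field over which $k'$ is solvable. Brauer's theorem gives an identity
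\[
 1=\sum_jm_j\operatorname{Ind}_{k_j}^k\rho_j\qquad(m_j\in\Z),
\]
with such intermediate fields $k_j$ and characters $\rho_j$ of finite order.

The conjecture is insensitive to enlarging $E$, so we may assume that $E$ contains the values of all $\rho_j$. Put $M_j:=M_{k_j}\otimes\rho_j$. Then
\[
 \oL(0,M)=\prod_j\oL(0,M_j)^{m_j},\qquad c^+(M)\in E^\times\prod_jc^+(M_j)^{m_j}.
\]
All these L-values are nonzero, by absolute convergence.

The determinant of $\Sym^{n-1}\oH^1(C)$ is $\Q(-b)$. Hence $M_j$ is attached to a cuspidal representation whose weight satisfies \eqref{type}, except possibly for finitely many Euler factors. On both the motivic and the automorphic side, these factors are finite and nonzero at $s=0$, and they are $\Aut(\C)$-equivariant. So the proof of Corollary \ref{cordel} applies to each $M_j$, and the result follows. \qed

\section{$p$-adic L-functions}\label{padic}

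\subsection{The result}

Fix a prime $p$, and identify $\C$ with $\C_p$ by a field isomorphism. Let $\Sigma$ be a CM type which is \emph{ordinary}: no place above $p$ is induced both by an element of $\Sigma$ and by an element of its complement. Write $p\cO_k=\p\q$, where $\p$ is supported at the places induced by $\Sigma$ and $\q$ at the others. Subscripts $\p$ and $\q$ denote completions. Fix nontrivial additive characters $\psi_v$ of $k_v$ for $v\mid\p$, and let $\psi$ be their product.

Let $\cG$ be the Galois group of the maximal abelian extension of $k$ unramified outside $p$, viewed as a quotient of $\A_f^\times$. Let $\chi$ be an algebraic Hecke character unramified outside $p$, with $\chi_\infty(z)=\prod_\iota\iota(z)^{a_\iota}$. It defines the character
\[
 \hat\chi(z):=\chi(z)\prod_\iota\iota(z_p)^{a_\iota}
\]
of $\cG$. If $\pi\in\Coh(\mu)$, then $\pi\otimes\chi\in\Coh(\mu+a)$. Write $\oL^p$ for the L-function without its Euler factors above $p$. Write $\gamma(s,\cdot\,,\psi_v)$ for the standard local gamma factor, shifted in the same way as the L-function.

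\begin{introtheorem}\label{main2}
There are numbers $\Omega_\iota\in\C^\times$ $(\iota\in\cE)$, depending only on the data fixed above, with the following property. For every $n\geq2$, every weight $\mu$ and every $\pi\in\Coh(\mu)$, there is a unique bounded $\C_p$-valued measure $\lambda_\pi$ on $\cG$ such that
\[
 \int_\cG\hat\chi\,d\lambda_\pi=\prod_{\iota\in\cE}\Omega_\iota^{-na_\iota}\cdot\Gamma_{\mu+a}(0)\cdot
 \frac{\oL^p(s,\pi\otimes\chi)}{\prod_{v\mid\p}\gamma(s,\pi_v\otimes\chi_v,\psi_v)}\bigg|_{s=0}
\]
for all $\chi$ unramified outside $p$ for which $\mu+a$ has type $\Sigma$.
\end{introtheorem}

The numbers $\Omega_\iota$ are ratios of complex and $p$-adic periods of $A_0$. They are defined next.

\subsection{The periods}\label{periods}

Let $R$ be the ring of integers of $\C_p$. The CM abelian variety $A_0$ has good reduction. So $A=\Lambda\otimes_{\cO_k}A_0$ and $A^\natural$ extend over $R$, together with the action of $\Delta$. We keep the same notation for these extensions. The ring $\cO_k\otimes\Z_p$ acts on $\Lie A$ through $\cO_\p$, and on the vector part $\overline V_R$ of $A^\natural$ through $\cO_\q$. Hence $A[\q^\infty]$ is \'etale, and $A[\p^\infty]$ is of multiplicative type and is the $p$-divisible group of the formal group $\hat A$.

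Let $T'\subset\Mat_n(k_\p)$ be the lattice dual to $\Lambda_\p$ under $\psi(\tr(w\xi))$, and put $T:=\Lambda_\q$. The characters of $\hat A$ are the $\mathsf e_w$, $w\in T'$, where
\[
 \mathsf e_w(\zeta)=\psi(-\tr(w\zeta))\qquad(\zeta\in A[\p^\infty](\C)=\Mat_n(k_\p)/\Lambda_\p).
\]
Their differentials span $V^*$.

For $\ell\geq1$, put $A_\ell:=\q^\ell\Lambda\otimes_{\cO_k}A_0$. The natural isogeny $q_\ell:A_\ell\to A$ is \'etale, with kernel $T/p^\ell T$. The induced map $A_\ell^\natural\to A^\natural$ identifies the vector part of $A_\ell^\natural$ with $p^\ell\overline V_R$. Modulo $p^\ell$ it therefore factors through a homomorphism
\[
 s_\ell:A_\ell\to A^\natural\qquad\textrm{over }R/p^\ell,
\]
which lifts $q_\ell$. The $s_\ell$ are compatible with each other and with the actions of $\Delta$ and $\cO_k$. Restricting them to the kernels of the $q_\ell$, we get in the limit a map $s:T\to\overline V_R$. Up to sign, this is the map which defines the universal vector extension of the \'etale group $A[\q^\infty]$ by push-out \cite{MM}. So its image spans $\overline V$.

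The maps $w\mapsto d\mathsf e_w$ and $s$ are $\cO_k$-linear and functorial in $\Lambda$. Hence there are $\Omega_\iota\in\C^\times$, depending only on $A_0$ and $\psi$, such that
\begin{equation}\label{omega}
 d\mathsf e_w=\Omega w:=(\Omega_\iota\,\iota(w))_{\iota\in\Sigma},\qquad
 s(-u)=\Omega^{-1}u:=(\Omega_\iota^{-1}\iota(u))_{\iota\notin\Sigma}
\end{equation}
for all $w\in T'$ and $u\in T$.

\subsection{Integrality}

Let $\cL$ be the space of locally polynomial $\C$-valued functions on $T'\times T$. Let $\cL^+$ be the submodule of $R$-valued functions, so that $\cL=\cL^+[1/p]$. In this subsection we rescale $dw$ to be a basis of $\wedge^d\Lie A$ over $R$.

Let $\Phi_\p$ be a $\Lambda_\p$-invariant Schwartz function on $\Mat_n(k_\p)$, let $\Phi_\q$ be a locally constant function on $T$, extended by zero, and let $P\in\cP$. Put
\begin{equation}\label{Psi}
 \Psi(w,u):=\hat\Phi_\p(w)\,\Phi_\q(u)\,P(\Omega w,\Omega^{-1}u)\,dw\in\cL\,dw.
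\end{equation}
Here $\hat\Phi_\p(w)=\int\Phi_\p(\xi)\psi(\tr(w\xi))\,d\xi$, and $\Lambda_\p$ has volume $1$. This identifies $\cL\,dw$ with the tensor product of the three spaces of data.

Let $f$ be a finitely supported $\Delta$-invariant $R$-valued function on the torsion points of $A$ of order prime to $p$, with $f(0)=0$ and $\sum f=0$. View it as a function on $\Mat_n(\A_f^p)$. The rule
\[
 \Psi\mapsto\int_{\R_+}\sum_{\xi\in\Mat_n(k)}f(\xi)\,\Phi_\p(\xi)\,\Phi_\q(\xi)\,\varphi_P(\xi)
\]
is a closed equivariant form on $B$. It defines a functional
\[
 e:\oH_{d-1}(\Delta,\cL\,dw)\to\C.
\]

\begin{prpl}\label{integral}
The functional $e$ takes values in $R$ on the image of $\oH_{d-1}(\Delta,\cL^+dw)$.
\end{prpl}
\begin{proof}
\emph{The generic fibre.} Put
\[
 D_\ell:=A_\ell[p^\ell]=A[\p^\ell]\times T/p^\ell T.
\]
To a point $(\zeta_1,\zeta_2)$ of $D_\ell$ attach the characteristic functions $\Phi_\p$ of $-\zeta_1+\Lambda_\p$ and $\Phi_\q$ of $-\zeta_2+p^\ell T$. Then $\hat\Phi_\p(w)=\mathsf e_w(\zeta_1)$ on $T'$, and \eqref{Psi} identifies $\varinjlim_\ell\cP_{D_\ell}$ with $\cL\,dw$. The transition maps are given by pull-back. Lift $f$ to the torsion points of $A_\ell$ of order prime to $p$. By Proposition \ref{rep} for $(A_\ell,D_\ell)$, we have $e=\pm e_f$ under this identification.

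\emph{Two integral complexes.} For $N\geq1$ put
\[
 \cC^+:=\varinjlim_\ell\RG(A_\ell\setminus D_\ell,\,q_\ell^*\cO^\natural),\qquad
 \cC_N:=\varinjlim_\ell\RG\big((A_\ell\setminus D_\ell)_{R/p^N},\,\cO\big),
\]
where the first complex is formed over $R$. Then $\cC^+[1/p]$ is the limit of the complexes $\cC$ of Section \ref{alg} for the $A_\ell$. The maps $s_\ell$ with $\ell\geq N$ give a $\Delta$-equivariant morphism $s^*:\cC^+\to\cC_N$. The points in the support of $f$ are sections disjoint from $D_\ell$, and $s_\ell$ sends them to their torsion lifts. So $\ev_f$ is defined on both complexes, and it is compatible with $s^*$.

The transition maps on $\oH^1(A_\ell,\cO)$, which is dual to $p^\ell\overline V_R$, are divisible by $p$. The same then holds on $\oH^i=\wedge^i\oH^1$ for $i>0$. Hence
\begin{equation}\label{modp}
 \varinjlim_\ell\RG\big((A_\ell)_{R/p^N},\cO\big)=R/p^N.
\end{equation}

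\emph{Local cohomology.} The subscheme $D_\ell$ is a flat local complete intersection of codimension $d$. So all local cohomology along it is concentrated in degree $d$. The ring of functions on $\hat A$ is $R[[T']]$, with $w$ corresponding to $\mathsf e_w$. A class in $\oH^d_{A[\p^\ell]}(A,\cO)$ defines a function on $T'$ with values in $R\,dw$: multiply the class by $\mathsf e_w$ and take the residue. This construction commutes with base change. Over $\C$, it sends the class $P(-\partial_z)[1/z_1\cdots z_d]$ at $\zeta_1$ to $\mathsf e_w(\zeta_1)P(\Omega w)\,dw$. Over $R/p^N$, the residue pairing identifies local cohomology with the continuous dual of the ring of functions on $\hat A$. This dual is the module of locally constant functions $T'\to R/p^N$.

The restrictions of the $s_\ell$ to $\hat A$ define in the limit an $\cO_k$-equivariant splitting of $A^\natural$ over $\hat A$. Let $\mathbf u$ be the resulting projection to $\overline V_R$. It is a homomorphism, so it kills torsion points, and its differential is the projection along $V$. Thus on the infinitesimal neighbourhoods of $D_\ell$ we have $q_\ell^*\cO^\natural=\cO[\mathbf u]$. Over $\C$, $\mathbf u$ is the coordinate $u$ of Section \ref{alg} at every point of $D_\ell$. Modulo $p^N$, for $\ell\geq N$, the function $\mathbf u\circ s_\ell$ is constant on the component of $-u\in T/p^\ell T$. By \eqref{omega}, its value there is $\Omega^{-1}u$.

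Taking residues on $\hat A$ and substituting $\Omega^{-1}u$ for $\mathbf u$ therefore defines a map
\[
 \varinjlim_\ell\oH^d_{D_\ell}(A_\ell,q_\ell^*\cO^\natural)\to\cL^+dw.
\]
After inverting $p$, it is the identification \eqref{Psi}. Its reduction modulo $p^N$ is the map induced by $s^*$. Let $\cL_N$ be the module of locally constant functions $T'\times T\to R/p^N$. In view of \eqref{modp}, we obtain a commutative diagram
\[
 \begin{array}{ccccc}
 &&\HH_0(\Delta,\cC^+)&\xrightarrow{\ \mathrm{res}\ }&\oH_{d-1}(\Delta,\cL^+dw)\\
 &&\big\downarrow\,s^*&&\big\downarrow\\
 R/p^N&\longrightarrow&\HH_0(\Delta,\cC_N)&\longrightarrow&\oH_{d-1}(\Delta,\cL_N\,dw)
 \end{array}
\]
whose bottom row is exact.

\emph{Conclusion.} Let $\mathsf z\in\oH_{d-1}(\Delta,\cL^+dw)$. By \eqref{hyper}, the map $\mathrm{res}$ is surjective after inverting $p$. So there are $N\geq1$ and $\tilde{\mathsf z}\in\HH_0(\Delta,\cC^+)$ with $\mathrm{res}(\tilde{\mathsf z})=p^N\mathsf z$. By the diagram, $s^*\tilde{\mathsf z}$ comes from a constant. Since $\sum f=0$, it follows that $\ev_f(\tilde{\mathsf z})\in p^NR$. But $\ev_f(\tilde{\mathsf z})=\pm p^Ne(\mathsf z)$, so $e(\mathsf z)\in R$.
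\end{proof}

\subsection{Test functions away from $p$}

\begin{lem}\label{test}
Let $n\geq2$. There are finitely many triples $(\Phi_j,\alpha_j,\beta_j)$, where $\Phi_j$ is a Schwartz function on $\Mat_n(\A_f^p)$ with $\Phi_j(0)=0$ and $\int\Phi_j=0$, such that
\[
 \sum_j\int_{G(\A_f^p)}\Phi_j(g)\,m_{\beta_j,\alpha_j}(g)\,\chi(\det g)\abs{\det g}^s\,dg=\oL^p(s,\pi\otimes\chi)
\]
for all $\chi$ unramified outside $p$. The $\alpha_j$ may be taken to have the same degree.
\end{lem}
\begin{proof}
An unramified twist is a shift of $s$ at each place. So by \cite[Theorem 3.3]{GJ} we can satisfy everything except the two conditions on $\Phi_j$. We may use the spherical data at all unramified places, and we now modify the function at one such place $v$.

Put $K_v:=G(\cO_v)$, and let $\varpi$ be a uniformizer. Let $\mathsf t$ be the characteristic function of $K_v\operatorname{diag}(\varpi,1,\dots,1,\varpi^{-1})K_v$. Its eigenvalue on the spherical vector differs from its volume. Indeed, $\pi_v$ is unitary up to an unramified twist, so equality would force this vector to be fixed by the double coset, and hence by $\mathrm{SL}_n(k_v)$. This is impossible because $\pi_v$ is generic. Subtracting a multiple of $1_{K_v}$ from $\mathsf t$, we obtain a function $\Phi'$ whose zeta integral vanishes identically, with $\Phi'(0)=0$ and $\int\Phi'\neq0$.

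Do the same for $\pi_v^\vee$, and take the Fourier transform. By the local functional equation, we obtain $\Phi''$ whose zeta integral vanishes identically, with $\Phi''(0)\neq0$ and $\int\Phi''=0$. It now suffices to add suitable multiples of $\Phi'$ and $\Phi''$ to the spherical function.
\end{proof}

\subsection{Proof of Theorem \ref{main2}}

Choose a neat subgroup $K=K^pK_\p K_\q\subset G(\widehat{\cO}_k)$ which fixes all $\alpha_j$ and $\beta_j$, and under which all $\Phi_j$ are bi-invariant. Call $\chi$ \emph{allowed} if it is unramified outside $p$ and $\mu+a$ has type $\Sigma$. For such $\chi$, define $\Phi_{\p,\chi}$ and $\Phi_{\q,\chi}$ by
\[
 \hat\Phi_{\p,\chi}(w)=\chi(\det w)\,1_{K_\p}(w),\qquad
 \Phi_{\q,\chi}(u)=\chi(\det u)^{-1}\,1_{K_\q}(u),
\]
where the Fourier transform is normalized so that $T'=\Mat_n(\cO_\p)$. Put
\[
 J(\chi):=\prod_\iota\Omega_\iota^{-na_\iota}\sum_j\int_{Y\times Y}\chi(\det(g^{-1}h))\;\beta_j\wedge\Eis_{\mu+a}(\Phi_j\otimes\Phi_{\p,\chi}\otimes\Phi_{\q,\chi})\wedge\alpha_j.
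\]

\emph{The value of $J(\chi)$.} The forms $\chi(\det h)\beta_j$ and $\chi(\det g)^{-1}\alpha_j$ belong to $\pi\otimes\chi$ and its dual, so Proposition \ref{pair} applies. The zeta integral away from $p$ is given by Lemma \ref{test}. At $\q$ it is the volume of $K_\q$. At $\p$, by the local functional equation \cite[Theorem 3.3]{GJ}, it is a nonzero constant times $\prod_{v\mid\p}\gamma(s,\pi_v\otimes\chi_v,\psi_v)^{-1}$. Thus $J(\chi)$ is the right hand side of Theorem \ref{main2}, multiplied by a nonzero constant independent of $\chi$.

\emph{Boundedness.} The product of $\chi(\det(g^{-1}h))$ with the Eisenstein form is an $\End(F_\mu)$-valued form of level $K\times K$, whatever the conductor of $\chi$. So $J(\chi)$ is a sum over $j$ and over the finitely many components $\Delta\backslash B$ of $Y_K\times Y_K$. Fix one term. By weak approximation, represent the component by $(g,h)$ with $g_p=h_p=1$. Choose $\Lambda$, independently of $\chi$, so that $T'=\Mat_n(\cO_\p)$, $T=\Mat_n(\cO_\q)$, and $\Phi_j(g^{-1}\xi h)$ induces a function $f$ on the torsion of $A$ of order prime to $p$. The Poincar\'e dual of $\alpha_j\times\beta_j$ on this component is a class
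\[
 \mathsf z\in\oH_{d-1}(\Delta,\End(F_\mu)^*),
\]
which is also independent of $\chi$.

On $K_\p\times K_\q$ define
\[
 \Psi_0(w,u):=\bp_\mu(w,u),\qquad
 \delta(w,u):=\det(g^{-1}h)\,\det(w)\,\det(u)^{-1}\in\cG.
\]
Here $\bp_\mu$ is given by \eqref{pmu}, which makes sense for every $\mu$ because $w$ and $u$ are invertible. Extend $\Psi_0$ by zero to $T'\times T$. It is continuous, and hence bounded. By the homogeneity of $\bp_{\mu+a}$, the function \eqref{Psi} attached to $(\Phi_{\p,\chi},\Phi_{\q,\chi},\bp_{\mu+a})$, multiplied by $\chi(\det(g^{-1}h))$, equals
\[
 \prod_\iota\Omega_\iota^{na_\iota}\cdot\hat\chi(\delta(w,u))\,\Psi_0(w,u)
\]
up to a nonzero constant independent of $\chi$. In particular, $(\hat\chi\circ\delta)\Psi_0$ is a $\Delta$-invariant element of $\cL\,dw\otimes\End(F_\mu)$. It defines a map of $\Delta$-modules $\End(F_\mu)^*\to\cL\,dw$. Our term of $J(\chi)$ is a constant times the value of $e$ on the image of $\mathsf z$ under this map.

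Let $\phi=\sum_\chi c_\chi\hat\chi$ be a finite combination of allowed characters, with $\abs{\phi}_p\leq1$ on $\cG$. Then $(\phi\circ\delta)\Psi_0$ is locally polynomial, and it is bounded independently of $\phi$. The group $\Delta$ preserves an $R$-lattice in $\End(F_\mu)^*$. After multiplication by fixed powers of $p$, the class $\mathsf z$ comes from this lattice and $f$ is $R$-valued. Proposition \ref{integral} therefore gives
\begin{equation}\label{kummer}
 \Big|\sum_\chi c_\chi J(\chi)\Big|_p\leq C_0,
\end{equation}
with $C_0$ independent of $\phi$.

\emph{Density.} For a large and sufficiently divisible integer $a_0$, there is an unramified character $\chi_0$ with exponents $a_0$ on $\Sigma$ and $-a_0$ off $\Sigma$. It is allowed, and so are its twists by the characters of $\cG$ of finite order. Hence the allowed $\hat\chi$ span a dense subspace of the space of continuous functions on $\cG$. By \eqref{kummer}, $\hat\chi\mapsto J(\chi)$ extends uniquely to a bounded measure on $\cG$. Dividing it by the constant found above gives $\lambda_\pi$. \qed

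\end{document}
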